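\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{mathtools,amssymb}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\gE}{\gamma_{\mathrm E}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Impart}{Im}
\DeclareMathOperator{\Repart}{Re}

\title[Small gaps between zeros without the Riemann hypothesis]{Small gaps between zeros of the Riemann zeta function without the Riemann hypothesis}
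\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Recently, Durkan and Pearce-Crump proved under the Riemann hypothesis that, for every $\lambda>1/2$, a positive proportion of the gaps between consecutive zeros of the Riemann zeta function are at most $\lambda$ times the average spacing. In this article, we prove this unconditionally for $\lambda=0.53$. The obstacle is that a sparse set of zeros off the critical line may carry part of the mean square of a long Dirichlet polynomial. To bound this part, we show that sums over primes up to $T^{2/3}$ have uniformly integrable squares, and that the same holds up to $T^{7/9}$ after an explicit correction by products of two and three primes. We then apply a form of the inequality of Bondarenko and Heap to the local limit of the zeros.
\end{abstract}
\maketitle

\section{Introduction}

Let $0<\gamma_1\le\gamma_2\le\cdots$ be the ordinates of the zeros of the Riemann zeta function $\zeta(s)$ in the upper half-plane, listed with multiplicity. The normalized gaps
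\[
 \delta_n=\frac{(\gamma_{n+1}-\gamma_n)\log\gamma_n}{2\pi}
\]
have average $1$, and it is conjectured that $\mu=\liminf\delta_n$ equals $0$. In 1946, Selberg \cite{Selberg} announced that $\mu<1$. Under the Riemann hypothesis (RH), Montgomery \cite{Montgomery} obtained $\mu\le0.68$ in 1973 from his pair correlation theorem. In 1984, Montgomery and Odlyzko \cite{MO} and Conrey, Ghosh and Gonek \cite{CGG} lowered this to $0.5179$ and $0.5172$ by weighting the zeros with a Dirichlet polynomial. In 2026, Inoue \cite{Inoue} reached $0.50895$, and then Bondarenko and Heap \cite{BH} and, independently, Durkan and Pearce-Crump \cite{DPC} proved that $\mu\le1/2$.

As is noted in \cite{DPC}, RH is not essential for the last bound. A zero off the critical line has the same ordinate as its reflection, so infinitely many such zeros give $\mu=0$. This remark does not suffice if one asks for a positive proportion of small gaps. Let $N(T)$ be the number of $\gamma_n\le T$, and put
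\[
 D(\lambda)=\liminf_{T\to\infty}
 \frac{\#\{n:\ T<\gamma_n\le2T,\ \delta_n\le\lambda\}}{N(2T)-N(T)}.
\]
A classical problem is to prove $D(\lambda)>0$ for $\lambda$ as small as possible. Under RH, this was done for $\lambda=0.77$ by Conrey, Ghosh, Goldston, Gonek and Heath-Brown \cite{CGGGH}, for $0.6878$ by Soundararajan \cite{Sound}, for $0.6653$ by Wu \cite{Wu}, and for $0.6039$ by Bui, Goldston, Milinovich and Montgomery \cite{BGMM}, who used pair correlation. Durkan and Pearce-Crump \cite[Theorem~2]{DPC} proved under RH that
\begin{equation}\label{eq:DPC}
 D(\lambda)>0\qquad\text{for every }\lambda>1/2.
\end{equation}
The value $1/2$ is a natural limit. Lagarias and Rodgers \cite{LR} showed that the known correlations of the zeros are consistent with all normalized gaps being positive multiples of $1/2$.

Much less is known unconditionally. The work of Selberg and Fujii \cite{Fujii} gives $D(\lambda)>0$ for some $\lambda<1$; see \cite[\S9.26]{Titchmarsh}. Simoni\v c, Trudgian and Turnage-Butterbaugh \cite{STTB} made this explicit, and Zhao \cite{Zhao} improved their constants. Very recently, Lamzouri \cite{Lamzouri} adapted the pair correlation method to the unconditional problem. Our main result removes RH from \eqref{eq:DPC} for all $\lambda\ge0.53$.

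\begin{theorem}\label{thm:main}
Unconditionally, we have $D(0.53)>0$.
\end{theorem}

In particular, either a positive proportion of the zeros in $(T,2T]$ are multiple or off the critical line, or a positive proportion of the gaps join two simple critical zeros at distance at most $0.53$ times the average. The constant $0.53$ is smaller than the conditional constants of \cite{CGGGH,Sound,Wu,BGMM}. We do not reach the whole range of \eqref{eq:DPC}, and our proof gives no numerical value for $D(0.53)$.

In the proof we may assume that $o(N(T))$ zeros lie off the critical line. These zeros influence a set of ordinates $t$ of measure $o(T)$. The difficulty is that such a set might carry a positive part of the mean square of a Dirichlet polynomial. For a sum over primes of length at most $T^{1/2}$, this is excluded by its fourth moment, but the method of \cite{BH,DPC} needs lengths close to $T$. Our second result goes beyond the length $T^{1/2}$.

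\begin{theorem}\label{thm:primes}
Fix $0<\theta_1<\theta_2\le2/3$. For any measurable sets $E_T\subset[T,2T]$ of measure $o(T)$, we have
\[
 \int_{E_T}\Big|\sum_{T^{\theta_1}<p\le T^{\theta_2}}\frac1{p^{1/2+it}}\Big|^2\,dt=o(T).
\]
\end{theorem}

For comparison, the integral over all of $[T,2T]$ is asymptotic to $T\log(\theta_2/\theta_1)$. The exponent $2/3$ comes from the fourth moment of $\zeta(s)$, as does the exponent in Ingham's zero-density theorem \cite{Ingham}. Here, however, no power of $\log T$ may be lost.

In Section~\ref{sec:UI} we divide the prime factors of an integer into a core and a tail, and show that tails do not affect uniform integrability. In Section~\ref{sec:fourth} we use the twisted fourth moment of Hughes and Young \cite{HY} to treat cores consisting of one large prime, which proves Theorem~\ref{thm:primes}. In Section~\ref{sec:separated} we adapt the argument of Bondarenko and Heap to stationary separated sets, and in Section~\ref{sec:removing} we apply it to the local limit of the zeros. As in \cite{DPC}, we omit the primes below a small power of $T$ from the resonator. Finally, in Section~\ref{sec:proof} we complete the proof of Theorem~\ref{thm:main} by evaluating the resulting integrals with a device of Weingartner \cite{Weingartner}.

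\subsection*{Notation}

Throughout, $1/2<\lambda<2/3$ is fixed, $e(x)=e^{2\pi ix}$, and
\[
 L=\log(2T),\qquad X=\frac{TL}{2\pi},\qquad u_n=\frac{\log n}L,\qquad
 \varpi(n)=\frac{\Lambda(n)}{\sqrt n\log n}.
\]
We use the variable $x=tL/2\pi$, so that $e(u_nx)=n^{it}$, and we write $\|A\|_p^p=X^{-1}\int_X^{2X}|A(x)|^p\,dx$. For a function $\theta$ on $[0,1]$, put
\[
 \ell_\theta(x)=\sum_{2\le n\le2T}\theta(u_n)\varpi(n)e(u_nx).
\]
For $f\in C_c^\infty(\R)$ and a function or measure $A$ on $\R$, we define
\[
 \check f(z)=\int_\R f(u)e(uz)\,du,\qquad [A]_f=\check f*A.
\]
Thus $A\mapsto[A]_f$ multiplies $e(ux)$ by $f(u)$. We fix a smooth function $\chi_*:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $0<\eta<1/100$ we put $\chi(u)=\chi_*(u/\eta)$. The parameter $\eta$ is always kept fixed as $T\to\infty$. The letter $C$ denotes positive constants independent of $T$ and $\eta$, and $\gE$ is Euler's constant.

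\section{Uniform integrability of Dirichlet polynomials}\label{sec:UI}

Let $\cU$ be the class of families of functions $A=A_T$ such that $\|A\|_2\ll1$ and $\|A\ind_{E_T}\|_2\to0$ whenever $E_T$ has measure $o(X)$. We will use three properties of this class.
\begin{enumerate}
\item[(U1)] It is a linear space, and it contains $A$ if $\|A\|_p\ll1$ for some $p>2$.
\item[(U2)] If $\inf_{A'\in\cU}\limsup_{T\to\infty}\|A-A'\|_2=0$, then $A\in\cU$.
\item[(U3)] If $A\in\cU$ and $\|AB^2\|_2\ll1$, then $AB\in\cU$.
\end{enumerate}
The first two are immediate, and the third follows from $\|AB\ind_E\|_2^2\le\|A\ind_E\|_2\|AB^2\|_2$.

A \emph{partition} $\alpha$ is a finite, possibly empty, multiset of positive real numbers $\alpha_1\ge\cdots\ge\alpha_m$. We write $m(\alpha)=m$ and $|\alpha|=\alpha_1+\cdots+\alpha_m$. A \emph{test function} is a bounded function $c$ on the partitions with all parts at least $\eta$, which is Riemann integrable for each $m$ and vanishes for $|\alpha|>K$, where $K<1$. We then say that $c$ has degree at most $K$, and define
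\[
 P_c(x)=\sum_{m\ge0}\frac1{m!}\sum_{n_1,\dots,n_m\ge2}c(u_{n_1},\dots,u_{n_m})
 \prod_{i=1}^m\chi(u_{n_i})\varpi(n_i)e(u_{n_i}x).
\]
This is a Dirichlet polynomial of length at most $(2T)^K$. If $\alpha_S$ denotes the parts of $\alpha$ with indices in $S$, then
\begin{equation}\label{eq:product}
 P_cP_{c'}=P_{c*c'},\qquad (c*c')(\alpha)=\sum_{S\subset\{1,\dots,m\}}c(\alpha_S)c'(\alpha_{S^c}).
\end{equation}
Define a measure $\fm_\eta$ on partitions by
\[
 \int F\,d\fm_\eta=\sum_{m\ge0}\frac1{m!}\int_{(0,1]^m}F(\alpha_1,\dots,\alpha_m)
 \prod_{i=1}^m\frac{\chi(\alpha_i)^2\,d\alpha_i}{\alpha_i}.
\]

\begin{lemma}\label{lem:mean}
For every test function $c$, we have $\|P_c\|_2^2\to\int|c|^2\,d\fm_\eta$ as $T\to\infty$. This holds uniformly for all translates of $P_c$.
\end{lemma}

\begin{proof}
By the mean value theorem \cite[Corollary~3]{MV}, only the diagonal terms contribute. The coefficient of $n^{-1/2}e(u_nx)$ is at most $\sup|c|$ in modulus. It vanishes unless $n$ is a product of at most $1/\eta$ prime powers from $[e^{\eta L},e^L]$, so the integers $n$ that are not squarefree contribute $o(1)$. For squarefree $n=p_1\cdots p_m$, the coefficient is $c(u_{p_1},\dots,u_{p_m})\prod_i\chi(u_{p_i})$. The lemma now follows from Mertens' theorem.
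\end{proof}

We call a partition $\kappa$ a \emph{core} if $|\kappa|<1$ and all its parts exceed $1-|\kappa|$. The empty partition is a core. We call a partition $\tau$ \emph{$B$-dense} if
\begin{equation}\label{eq:dense}
 (\tau_1+\cdots+\tau_i)+\tau_i\le B\qquad\text{for every }i.
\end{equation}
Given $\alpha$ with $|\alpha|<1$, let $j$ be the largest index for which $(\alpha_1+\cdots+\alpha_j)+\alpha_j>1$, with $j=0$ if there is none. Then $\kappa=(\alpha_1,\dots,\alpha_j)$ is a core, and the \emph{tail} $\tau=(\alpha_{j+1},\dots)$ is $(1-|\kappa|)$-dense. Conversely, if $\kappa$ is a core and $\tau$ is $(1-|\kappa|)$-dense, then every part of $\tau$ is smaller than every part of $\kappa$, and their union has core $\kappa$ and tail $\tau$.

We say that a core \emph{splits} if it is the union of two, possibly empty, partitions with sums less than $1/2$ and less than $1/3$, respectively.

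\begin{lemma}\label{lem:split}
If a test function $c$ vanishes at almost every partition whose core does not split, then $P_c\in\cU$.
\end{lemma}

\begin{proof}
Consider the partitions with $|\alpha|<1$ whose core splits, whose parts are distinct, and for which no sum $(\alpha_1+\cdots+\alpha_i)+\alpha_i$ equals $1$. For each $m$ they form an open set, and $c$ vanishes almost everywhere outside these sets.

Take such an $\alpha$, and disjoint intervals $J_1,\dots,J_m$ in sufficiently small neighborhoods of its parts. If $c'$ is the indicator function of the corresponding box, then $P_{c'}=A_1\cdots A_m$ with $A_i=\ell_{\chi\ind_{J_i}}$. The factors belonging to the core can be grouped into two products, of degrees less than $1/2$ and $1/3$. By \eqref{eq:product} and Lemma~\ref{lem:mean}, these are bounded in the norms $\|\cdot\|_4$ and $\|\cdot\|_6$. Hence their product is bounded in $\|\cdot\|_{12/5}$ and lies in $\cU$.

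If $\alpha_i$ belongs to the tail, then $A_1\cdots A_{i-1}A_i^2$ has degree less than $1$. We can therefore attach the remaining factors one at a time by (U3) and Lemma~\ref{lem:mean}. Thus $P_{c'}\in\cU$. Since $c$ is a limit in $L^2(\fm_\eta)$ of linear combinations of such functions $c'$, the result follows from Lemma~\ref{lem:mean} and (U2).
\end{proof}

\section{Long prime sums and the fourth moment}\label{sec:fourth}

Lemma~\ref{lem:split} says nothing about primes larger than $T^{1/2}$. To treat them, we define a function $r$ on cores. For $|\kappa|<7/9$ let
\[
 r(\kappa)=\begin{cases}
 1&\text{if $\kappa$ has one part},\\
 1&\text{if $\kappa$ has two parts, both larger than $1/3$},\\
 -2&\text{if $\kappa$ has three parts, any two of which have sum larger than $1/2$}.
 \end{cases}
\]
In all other cases let $r(\kappa)=0$. For a partition $\alpha$ with core $\kappa$, we write $r(\alpha)=r(\kappa)$. The aim of this section is the following result.

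\begin{theorem}\label{thm:relation}
Let $F$ be a test function that depends only on $|\kappa|$ and on the tail $\tau$. Then $P_{rF}\in\cU$.
\end{theorem}

We first quote the twisted fourth moment. Let $\sigma_{z,z'}(n)=\sum_{ab=n}a^{-z}b^{-z'}$. For $\mathbf z=(z_1,\dots,z_4)$, let $\cZ_{\mathbf z}(h,k)$ be the meromorphic continuation of
\[
 \sum_{hm=kn}\frac{\sigma_{z_1,z_2}(m)\sigma_{z_3,z_4}(n)}{\sqrt{mn}}.
\]
It differs from
\begin{equation}\label{eq:Z11}
 \cZ_{\mathbf z}(1,1)=\frac{\prod_{i=1,2}\prod_{j=3,4}\zeta(1+z_i+z_j)}{\zeta(2+z_1+z_2+z_3+z_4)}
\end{equation}
only in the Euler factors at the primes dividing $hk$.

\begin{proposition}[{\cite[Theorem~1.1]{HY}}]\label{prop:HY}
Let $\Phi\ge0$ be a fixed smooth function supported in $[1/2,4]$, and let $\epsilon>0$. If $z_j\ll1/\log T$ and $hk\le T^{2/11-\epsilon}$, then
\begin{multline*}
 \int_\R\Big(\frac hk\Big)^{-it}\prod_{j=1,2}\zeta(\tfrac12+z_j+it)\prod_{j=3,4}\zeta(\tfrac12+z_j-it)\,\Phi\Big(\frac tT\Big)dt\\
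 =\sum_{\mathbf z'}\cZ_{\mathbf z'}(h,k)\int_\R\Big(\frac t{2\pi}\Big)^{\sum_j(z_j'-z_j)/2}\Phi\Big(\frac tT\Big)dt
 +O\big(T^{3/4+\epsilon}(hk)^{7/8}\big).
\end{multline*}
The sum has six terms, one for each way of dividing $z_1,z_2,-z_3,-z_4$ into a first pair $z_1',z_2'$ and a second pair $-z_3',-z_4'$.
\end{proposition}

Both sides, apart from the error term, depend only on $h/k$, so we need not assume $(h,k)=1$. Fix a real $v\in C_c^\infty((-1,1/50))$ equal to $1$ on $[0,1/100]$, and put
\[
 \Omega=\exp(-\ell_{1-\chi})=\sum_{d\ge1}\frac{\beta(d)}{\sqrt d}e(u_dx),\qquad M=[\Omega]_v.
\]
The function $\beta$ is real and multiplicative, satisfies $|\beta|\le1$, and is supported on integers with no prime factor above $y=e^{2\eta L}$. The next lemma is a mollified fourth moment bound of the kind used in \cite{HRS}. We will use the estimate
\begin{equation}\label{eq:mertens}
 \sum_{p\le2T}\frac{\min(1,Ru_p)}p\ll\log R\qquad(R\ge2).
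\end{equation}

\begin{lemma}\label{lem:mollified}
With $t=2\pi x/L$, we have
\[
 \int_{3X/4}^{3X}|\zeta(\tfrac12-it)M(x)|^4\,dx\ll_\eta X.
\]
\end{lemma}

\begin{proof}
Take $\Phi\ge1$ on $[3/4,3]$. Write $M^2=\sum_ha_hh^{-1/2+it}$, where $h\le(2T)^{1/25}$ and the $a_h\ll h^\epsilon$ are real. Multiply the formula of Proposition~\ref{prop:HY} by $a_ha_k/\sqrt{hk}$ and sum over $h$ and $k$. The left side is holomorphic for $|z_j|\le j/L$, and we want its value at $\mathbf z=0$. By the maximum principle, it suffices to bound it by $O_\eta(T)$ when $|z_j|=j/L$. The error terms contribute $O(T^{9/10})$, the integrals on the right are $O(T)$, and $\cZ_{\mathbf z'}(1,1)\ll L^4$ by \eqref{eq:Z11}.

Insert $v(u)=\int\check v(w)e(-uw)\,dw$ in each of the four factors $M$. This gives
\[
 \sum_{h,k}\frac{a_ha_k}{\sqrt{hk}}\cZ_{\mathbf z'}(h,k)
 =\cZ_{\mathbf z'}(1,1)\int_{\R^4}\prod_{p\le y}\frac{\mathcal E_p(\mathbf w)}{\mathcal E_p^0}\prod_{j=1}^4\check v(w_j)\,d\mathbf w.
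\]
Here $\mathcal E_p^0$ is the Euler factor of $\cZ_{\mathbf z'}(1,1)$, and
\[
 \mathcal E_p(\mathbf w)=\sum_{d_1d_2m=d_3d_4n}
 \frac{\sigma_{z_1',z_2'}(m)\sigma_{z_3',z_4'}(n)}{d_1d_2m}\prod_{j=1}^4\beta(d_j)e(-u_{d_j}w_j),
\]
with all variables running over powers of $p$. We have $1/\mathcal E_p^0=1-4/p+O(u_p/p+p^{-2})$ and $\mathcal E_p(\mathbf w)=1+A_pA_p'/p+O(p^{-2})$, where $A_p'\ll1$ and
\[
 A_p=p^{-z_1'}+p^{-z_2'}-(1-\chi(u_p))\big(e(-u_pw_1)+e(-u_pw_2)\big)\ll\min(1,Ru_p)
\]
with $R=1/\eta+|w_1|+|w_2|$. By \eqref{eq:mertens}, the product over $p\le y$ is $O(R^C(\eta L)^{-4})$. Since $\check v$ decays rapidly, the sum over $h$ and $k$ is $O_\eta(1)$.
\end{proof}

Now fix $f\in C_c^\infty((1/2,7/9))$, and fix $\psi\in C_c^\infty((4/9,1))$ equal to $1$ on $[1/2,7/9]$. Put
\begin{equation}\label{eq:cf}
 c_f(\alpha)=f(|\alpha|)\sum_{S\subset\{1,\dots,m\}}(-1)^{m-\#S}\psi(|\alpha_S|).
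\end{equation}

\begin{lemma}\label{lem:typeI}
For each $\eta$ there is $U\in\cU$ such that
\[
 \limsup_{T\to\infty}\|P_{c_f}-U\|_2\ll_f\eta^{-C}e^{-1/(100\eta)}.
\]
\end{lemma}

\begin{proof}
Choose $\psi_1\in C_c^\infty((-1,1/3))$ equal to $1$ on $[0,\max\supp f-4/9]$, and put $A=[\exp(-\ell_\chi)]_{\psi_1}$. By \eqref{eq:product},
\[
 P_{c_f}=\big[\,[\exp\ell_\chi]_\psi\,A\,\big]_f=\big[\,[\Omega\exp\ell_1]_\psi\,A\,\big]_f.
\]
We define
\[
 U=\big[\,[M\exp\ell_1]_\psi\,A\,\big]_f.
\]

First we show that $U\in\cU$. Since $\psi$ vanishes on $[1,\infty)$, we may replace $\exp\ell_1$ here by $\sum_{n\le2T}n^{-1/2+it}$. For $3T/4\le t\le3T$, this sum equals $\zeta(\frac12-it)+O(T^{-1/2})$ by \cite[Theorem~4.11]{Titchmarsh}. All the functions being convolved are then $O_\eta(T^C)$ on $\R$, so translations by more than $X/8$ are negligible in both convolutions. Lemma~\ref{lem:mollified} bounds the fourth moment of the first factor, and Lemma~\ref{lem:mean} bounds the sixth moment of $A$. The inequalities of Minkowski and H\"older now give $\|U\|_{12/5}\ll_{\eta,f}1$.

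To estimate $P_{c_f}-U$, let $\tn{B}_p^p$ denote the mean of $|B|^p$ over the whole real line. This norm is translation invariant, so $\tn{[B]_g}_p\ll_g\tn B_p$. With respect to this mean, the $e(u_px)$ are independent and uniformly distributed on the unit circle. Hence, if $|\theta(u)|\le9\min(1,Ru)$ with $R\ge2$, then
\begin{equation}\label{eq:euler}
 \tn{\exp\ell_\theta}_4^4=\prod_{p\le2T}\Big(1+\frac{4|\theta(u_p)|^2}p+O(p^{-3/2})\Big)\ll R^C
\end{equation}
by \eqref{eq:mertens}. In particular $\tn A_4\ll_f\eta^{-C}$.

Fix a smooth $v_1$ supported in $[1/100,2]$ and equal to $1-v$ on $[0,1]$. The polynomial $P_{c_f}-U$ has length at most $(2T)^{7/9}$. The mean value theorem and H\"older's inequality give
\[
 \|P_{c_f}-U\|_2\ll\tn{P_{c_f}-U}_2\ll_f\eta^{-C}\,\tn{[\Omega]_{v_1}\exp\ell_1}_4.
\]
Put $v_2(u)=v_1(u)e^{-u/\eta}$, so that $v_1(u)=\int\check v_2(w)e^{u/\eta}e(-uw)\,dw$. The function $n\mapsto e^{u_n/\eta}e(-u_nw)$ is completely multiplicative. Therefore
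\[
 [\Omega]_{v_1}\exp\ell_1=\int_\R\check v_2(w)\exp\ell_{\theta_w}\,dw,\qquad
 \theta_w(u)=1-(1-\chi(u))e^{u/\eta}e(-uw).
\]
We may apply \eqref{eq:euler} to $\theta_w$ with $R=1/\eta+|w|$. Integration by parts gives $\check v_2(w)\ll_j\eta^{-j}e^{-1/(100\eta)}(1+|w|)^{-j}$ for every $j\ge0$. The lemma follows from Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relation}]
We evaluate the sum in \eqref{eq:cf} when $|\alpha|<7/9$ and the core $\kappa$ does not split. For each subset $S$ of the parts of $\kappa$, either $|\kappa_S|\ge1/2$ or $|\kappa|-|\kappa_S|\ge1/3$. In the second case $|\kappa_S|+|\tau|<4/9$. Thus, for every subset $S'$ of the tail, $\psi(|\kappa_S|+|\tau_{S'}|)$ equals $1$ in the first case and $0$ in the second. If the tail is non-empty, the alternating sum over $S'$ vanishes.

If the tail is empty, the sum in \eqref{eq:cf} equals
\[
 \sum_{S:\ |\kappa_S|\ge1/2}(-1)^{m-\#S}.
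\]
All parts exceed $2/9$, so $m\le3$. For $m=1$ the sum is $1$. For $m=2$ it is $0$ if $\kappa_1\ge1/2$; otherwise $\kappa_2\ge1/3$, because $\kappa$ does not split, and the sum is $1$. For $m=3$ every part is less than $1/3$. Hence any two parts have sum at least $1/2$, and the sum is $1-3=-2$.

Put $r_f(\alpha)=f(|\alpha|)r(\alpha)\ind_{\tau=\varnothing}$. We have shown that $c_f-r_f$ satisfies the hypothesis of Lemma~\ref{lem:split}. By Lemma~\ref{lem:typeI}, the distance from $P_{r_f}$ to $\cU$, in the sense of (U2), is $O_f(\eta^{-C}e^{-1/(100\eta)})$. But $P_{r_f}$ does not depend on $\eta$, since all parts in the support of $r_f$ exceed $2/9$. Letting $\eta\to0$, we obtain $P_{r_f}\in\cU$. By Lemma~\ref{lem:mean} and (U2), the same holds when $f$ is the indicator function of an interval.

It remains to attach the tails. Take $s\in(1/2,7/9)$, and a partition $\tau$ with distinct parts that satisfies \eqref{eq:dense} strictly with $B=1-s$. Let $J$ be an interval in a small neighborhood of $s$, and let $J_1,\dots,J_k$ be disjoint intervals in small neighborhoods of the parts of $\tau$. If $F$ is the indicator function of the set where $|\kappa|\in J$ and the tail lies in this box, then
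\[
 P_{rF}=P_{r_{\ind_J}}\,\ell_{\chi\ind_{J_1}}\cdots\ell_{\chi\ind_{J_k}}.
\]
This belongs to $\cU$ by repeated use of (U3), as in Lemma~\ref{lem:split}. Every $F$ in the theorem is a limit in $L^2(r^2\,d\fm_\eta)$ of linear combinations of such indicator functions. Lemma~\ref{lem:mean} and (U2) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Take $\eta<\theta_1/2$, and let $c$ be the indicator function of the partitions with a single part in $(\theta_1,\theta_2]$. The complex conjugate of the prime sum differs from $P_c$ by $o(1)$ in mean square. The contribution of parts below $1/2$ is covered by Lemma~\ref{lem:split}. Cores with at least two parts have sum larger than $2/3$, so the rest is covered by Theorem~\ref{thm:relation} with $F=\ind_{\tau=\varnothing}\ind_{|\kappa|\in(\theta_1,\theta_2]}$.
\end{proof}

\section{An inequality for separated sets}\label{sec:separated}

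Let $\cX$ be the space of sets $S\subset\R$ whose distinct points are at distance at least $\lambda$. It is compact in the vague topology of the counting measures $\mu_S$. Let $\nu$ be a translation invariant probability measure on $\cX$, and let $\E$ denote expectation with respect to $\nu$. For $\varphi\in C_c^\infty(\R)$,
\[
 [\mu_S]_\varphi(x)=\sum_{x'\in S}\check\varphi(x-x')
\]
is a bounded stationary process, and it is continuous in $S$.

Fix an even real $\vartheta\in C_c^\infty(\R)$ with $\vartheta(0)=1$ and $\check\vartheta\ge0$. Let $\chi_1$ be the product of $\chi$ and a fixed smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\begin{gather*}
 \eps=\eta^{1/4},\qquad \sigma(u)=(1-\eps)\vartheta(\eps u),\\
 \varphi_0(u)=(1-\chi(|u|))\sigma(u)\frac{\sin\pi\lambda u}{\pi u},\qquad
 \varphi_1(u)=\frac{\chi_1(u)\sigma(u)}u.
\end{gather*}
Note that $|\sigma|\le1$. We consider the processes
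\[
 b=[\mu_S]_{\varphi_0}-\varphi_0(0),\qquad Y=[\mu_S]_{\varphi_1},\qquad H=e^Y.
\]
The process $H$ plays the role of $1/\zeta$ with the small primes removed. Let $\varrho$ be its spectral measure, so that $\E|[H]_f|^2=\int|f|^2\,d\varrho$. It is supported in $[0,\infty)$.

The following inequality is a stationary form of the argument of Bondarenko and Heap \cite{BH}, in which a quotient of shifted zeta functions is tested against a M\"obius resonator; see also \cite[\S2]{DPC}.

\begin{proposition}\label{prop:separated}
Let $\eta$ be sufficiently small, and suppose that
\begin{equation}\label{eq:b-moment}
 \E b^{2j}\le(8\eta^2j)^j\qquad\text{for }j=\lfloor1/(3\eta)\rfloor.
\end{equation}
Then, for every $0<K<1$,
\[
 \int_{[0,K]}\sin\big(\pi\lambda(1+2u)\big)\,d\varrho(u)\ge-1.
\]
\end{proposition}

\begin{proof}
Put $\xi=\mu_S*\ind_{[-\lambda/2,\lambda/2]}$ and $g=2\pi i[\xi]_{\chi\sigma}$. The separation gives $0\le\xi\le1$ almost everywhere. The kernel $\check\sigma$ is nonnegative and has integral $1-\eps$. Hence
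\[
 \lambda+\frac1\pi\Impart g+b=\eps\lambda+[\xi]_\sigma\in[\eps\lambda,\,1-\eps(1-\lambda)].
\]
Since $1/2<\lambda<2/3$, it follows that
\begin{equation}\label{eq:herglotz}
 \Impart(e^{\pi i\lambda}e^g)\ge0\qquad\text{wherever }|b|\le\eps/3.
\end{equation}
By \eqref{eq:b-moment}, the opposite event has probability at most $(72\eta^2j/\eps^2)^j\le(24\eta^{1/2})^j$.

We also have $|Y|+|g|\ll1/\eta$. Indeed, decompose $\varphi_1$ smoothly into dyadic pieces supported on $u\asymp V$, where $\eta\ll V\ll1$. Each piece has a kernel that is $O((1+V|x|)^{-2})$, so it contributes $O(1/V)$ to $Y$. In the same way, each of the $O(\log(1/\eta))$ dyadic pieces of $\chi\sigma$ contributes $O(1)$ to $g$.

Comparing multipliers, we find that
\[
 g(x)=Y(x+\lambda/2)-Y(x-\lambda/2)+g_1(x),
\]
where $g_1$ is bounded and has spectrum in $[1,\infty)$. With $H_\pm(x)=H(x\pm\lambda/2)$, this gives $e^gH_-=e^{g_1}H_+$.

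Let $\Pi$ be the spectral projection of the translation group on $L^2(\nu)$ onto the frequencies in $(-\infty,K]$, and put $R=\Pi H_-$. The bounded process $e^g$ has spectrum in $[0,\infty)$, so multiplication by it preserves the kernel of $\Pi$. Also, $(e^{g_1}-1)H_+$ has spectrum in $[1,\infty)$. Consequently $\Pi(e^gR)=\Pi(e^gH_-)=\Pi H_+$, and
\begin{equation}\label{eq:form}
 \E\big(e^g|R|^2\big)=\E\big(\Pi H_+\overline{\Pi H_-}\big)=\int_{[0,K]}e(\lambda u)\,d\varrho(u).
\end{equation}

By M.~Riesz's theorem and transference \cite{CW}, the projection $\Pi$ is bounded on $L^4(\nu)$ by an absolute constant. Hence $\E|R|^4\le e^{C/\eta}$. Multiply \eqref{eq:form} by $e^{\pi i\lambda}$ and take imaginary parts. By \eqref{eq:herglotz} and the Cauchy--Schwarz inequality,
\[
 \int_{[0,K]}\sin\big(\pi\lambda(1+2u)\big)\,d\varrho(u)\ge-e^{C/\eta}(24\eta^{1/2})^{j/2}.
\]
The right side tends to $0$ as $\eta\to0$.
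\end{proof}

\section{Removing the exceptional zeros}\label{sec:removing}

Let $\cP$ be the Poisson process on $(0,1]$ with intensity $du/u$. The sum $|\cP|$ of its points has the Dickman distribution, whose density is $e^{-\gE}$ on $(0,1]$; see \cite[Chapter~4]{ABT}. When $|\cP|<1$, the core $\kappa$ and the infinite tail of $\cP$ are defined as in Section~\ref{sec:UI}. Only points larger than $1-|\cP|$ can belong to the core.

Put $q(s)=\min(1,11/3-4s)$, and define a function on cores by
\begin{equation}\label{eq:a}
 a(\kappa)=\begin{cases}
 1&\text{if $\kappa$ is empty, or has two parts and splits},\\
 (-1)^{m(\kappa)+1}q(|\kappa|)r(\kappa)&\text{otherwise}.
 \end{cases}
\end{equation}
Note that $r$ vanishes on the cores in the first case. By Lemma~\ref{lem:split} and Theorem~\ref{thm:relation}, for every $f\in C_c^\infty((-1,1))$ we have
\begin{equation}\label{eq:aUI}
 P_{c'}\in\cU,\qquad\text{where }c'(\alpha)=(-1)^{m(\alpha)}a(\kappa)f(|\alpha|).
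\end{equation}
Finally, let $W(x)=-\sin(\pi\lambda(3-2x))$ and
\[
 \mathcal J(\lambda)=e^{\gE}\,\E\Big(\big(2a(\kappa)-a(\kappa)^2\big)W(1-|\cP|)\ind_{|\cP|<1}\Big).
\]

\begin{proposition}\label{prop:criterion}
If $D(\lambda)=0$, then $\mathcal J(\lambda)\le0$.
\end{proposition}

For the rest of this section, suppose that $D(\lambda)=0$. Let $T\to\infty$ along a sequence on which only $o(X)$ of the $\gamma_n\in(T,2T]$ have $\delta_n\le\lambda$. Put
\[
 S_T=\Big\{\frac{\gamma_nL}{2\pi}:\ T<\gamma_n\le2T,\ \delta_{n-1}>\lambda,\ \delta_n>\lambda\Big\}.
\]
Then $S_T\in\cX$. A zero represented in $S_T$ shares its ordinate with no other zero, so it lies on the critical line. We call all other non-trivial zeros \emph{exceptional}. Only $o(X)$ of them have ordinates in $(T,2T]$.

After passing to a subsequence, the distribution of $S_T-x$, for $x$ uniform in $[X,2X]$, converges weakly to a translation invariant probability measure $\nu$ on $\cX$. For a smooth $\varphi$ supported in $[-2,2]$, put
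\[
 Q_\varphi(x)=\varphi(0)-\frac1L\sum_{n\ge2}\frac{\Lambda(n)}{\sqrt n}
 \big(\varphi(u_n)e(u_nx)+\varphi(-u_n)e(-u_nx)\big).
\]

\begin{lemma}\label{lem:explicit}
There are sets $E_T\subset[X,2X]$ of measure $o(X)$ and numbers $\epsilon_T\to0$ such that
\[
 Q_\varphi(x+h)-[\mu_{S_T}]_\varphi(x+h)\ll_\varphi\epsilon_T(1+|h|)^{40}
\]
for all $x\in[X,2X]\setminus E_T$ and all real $h$.
\end{lemma}

\begin{proof}
The left side is $O_\varphi(T)$, so we may assume $|h|\le X/2$, provided that $\epsilon_T\ge1/L$. Write the zeros as $\rho=1/2+\delta+i\gamma$, and put $z_\rho=(\gamma-i\delta)L/2\pi$. The explicit formula \cite[Theorem~5.12]{IK} and Stirling's formula give
\[
 \sum_\rho\check\varphi(x-z_\rho)=Q_\varphi(x)+O_\varphi(1/L)\qquad(X/2\le x\le3X).
\]
Integration by parts gives $\check\varphi(z)\ll_\varphi e^{4\pi|\Impart z|}(1+|\Repart z|)^{-40}$. Hence the difference in the lemma is $O_\varphi(\Delta(x)(1+|h|)^{40})$, where
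\[
 \Delta(x)=\frac1L+\sum_{\rho\text{ exceptional}}e^{2|\delta|L}\Big(1+\Big|x-\frac{\gamma L}{2\pi}\Big|\Big)^{-40}.
\]
It remains to show that $\Delta(x)=o(1)$ outside a set of measure $o(X)$.

The zeros with $\gamma\notin(T,2T]$ contribute $o(1)$ when $X+\sqrt X\le x\le2X-\sqrt X$. Let $\Delta_1$ be the contribution of the other exceptional zeros. By Selberg's density theorem \cite[Theorem~9.19(C)]{Titchmarsh}, the number of zeros with $0<\gamma\le2T$ and $|\delta|\ge\delta_0$ is $O(T^{1-\delta_0/4}L)$, uniformly for $\delta_0\ge0$. This gives $\sum_{T<\gamma\le2T}e^{|\delta|L/5}\ll X$. By the Cauchy--Schwarz inequality,
\[
 \int_X^{2X}\Delta_1(x)^{1/20}\,dx
 \ll\sum_{\substack{\rho\text{ exceptional}\\T<\gamma\le2T}}e^{|\delta|L/10}=o(X).
\]
The lemma follows from Markov's inequality.
\end{proof}

We now use the notation of Section~\ref{sec:separated} for the limit measure $\nu$. Write $\sigma(\alpha)=\prod_i\sigma(\alpha_i)$.

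\begin{lemma}\label{lem:sandwich}
The bound \eqref{eq:b-moment} holds. Moreover, for every real $f\in C_c^\infty((-1,1))$,
\[
 \int f(|\alpha|)^2\big(2a(\kappa)\sigma(\alpha)-a(\kappa)^2\big)\,d\fm_\eta
 \le\int f^2\,d\varrho\le\int f(|\alpha|)^2\,d\fm_\eta.
\]
\end{lemma}

\begin{proof}
The process $b$ is bounded. For $S=S_T$ and $x\notin E_T$, Lemma~\ref{lem:explicit} gives $b(x)=-2\Repart B(x)+o(1)$, where
\[
 B(x)=\frac1L\sum_{n\le e^{2\eta L}}\frac{\Lambda(n)\varphi_0(u_n)}{\sqrt n}e(u_nx).
\]
Hence $\E b^{2j}\le\limsup\|2B\|_{2j}^{2j}$. We have $|\varphi_0|\le1$ and $2\eta j\le2/3$. By the mean value theorem, the $2j$th moment of the part of $B$ supported on primes is at most
\[
 (1+o(1))\,j!\Big(\sum_{p\le e^{2\eta L}}\frac{u_p^2}p\Big)^j=(1+o(1))\,j!\,(2\eta^2)^j.
\]
The squares of primes have norm $O_\eta(1/L)$ for the same reason, and the higher powers are $O(1/L)$ pointwise. This proves \eqref{eq:b-moment}.

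Next let $c(\alpha)=(-1)^{m(\alpha)}\sigma(\alpha)f(|\alpha|)$. Since $\varphi_1$ is supported in $[\eta,2]$, we have
\[
 P_c=\Big[\sum_{m\le1/\eta}\frac{Q_{\varphi_1}^m}{m!}\Big]_f,\qquad
 [H]_f=\Big[\sum_{m\le1/\eta}\frac{Y^m}{m!}\Big]_f.
\]
The process $Y$ is bounded and $\check f$ decays rapidly. Thus, for $S=S_T$, Lemma~\ref{lem:explicit} shows that $P_c-[H]_f=o(1)$ uniformly on $[X,2X]\setminus E_T$. Since $[H]_f$ is bounded and continuous in $S$, we get
\[
 \int f^2\,d\varrho=\lim_{T\to\infty}\big(\|P_c\|_2^2-\|P_c\ind_{E_T}\|_2^2\big).
\]
The upper bound follows from Lemma~\ref{lem:mean}. By \eqref{eq:aUI},
\[
 \limsup_{T\to\infty}\|P_c\ind_{E_T}\|_2^2\le\lim_{T\to\infty}\|P_c-P_{c'}\|_2^2=\int(c-c')^2\,d\fm_\eta,
\]
and this gives the lower bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Put $u_*=(1-\lambda)/(2\lambda)<1/2$. The function $\sin(\pi\lambda(1+2u))=-W(1-u)$ is positive on $[0,u_*)$ and negative on $(u_*,1)$. Take real functions $f_+\in C_c^\infty((-1,1))$ and $f_-\in C_c^\infty((u_*,1))$ such that
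\[
 f_+(u)^2\ge-W(1-u)\quad\text{on }[0,u_*],\qquad f_-(u)^2\le W(1-u)\quad\text{on }(u_*,1).
\]
Apply Proposition~\ref{prop:separated} with $K=\max\supp f_-$. By Lemma~\ref{lem:sandwich}, for all small $\eta$,
\begin{equation}\label{eq:eta}
 \int\Big(f_-(|\alpha|)^2\big(2a(\kappa)\sigma(\alpha)-a(\kappa)^2\big)-f_+(|\alpha|)^2\Big)d\fm_\eta\le1.
\end{equation}

The total mass of $\fm_\eta$ is $Z_\eta=\exp\int_0^1\chi(u)^2\,du/u$, which tends to infinity as $\eta\to0$. The measure $\fm_\eta/Z_\eta$ is the law of the process $\cP_\eta$ obtained by keeping each point $u$ of $\cP$ independently with probability $\chi(u)^2$. Only points below $2\eta$ are removed. Hence $|\cP_\eta|\to|\cP|$ almost surely, and if $|\cP|<1$, then $\cP_\eta$ and $\cP$ have the same core for all small $\eta$. Moreover, $\sigma=1+O(\eta^{1/4})$ on $[0,1]$, and the expected number of points of $\cP_\eta$ is at most $\log(1/\eta)$. So $\sigma(\cP_\eta)\to1$ in probability.

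Divide \eqref{eq:eta} by $Z_\eta$ and let $\eta\to0$. Dominated convergence gives
\[
 \E\Big(f_-(|\cP|)^2\big(2a(\kappa)-a(\kappa)^2\big)-f_+(|\cP|)^2\Big)\le0.
\]
Now let $f_-^2$ and $f_+^2$ tend boundedly to the positive and negative parts of $W(1-u)$ on $(0,1)$. When $|\cP|\le u_*$, the core is empty and $2a-a^2=1$. We obtain $\mathcal J(\lambda)\le0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to show that $\mathcal J(0.53)>0$. Define $d:(0,1)\to[0,1]$ by
\[
 e^{\gE}\,\mathbb P\big(\cP\text{ is $1$-dense},\ 1-|\cP|\in dx\big)=d(x)\,dx.
\]
Let $d\kappa$ be the measure $\prod_id\kappa_i/\kappa_i$ on cores $\kappa_1>\cdots>\kappa_m$, the empty core having mass $1$. Let $\omega$ be Buchstab's function. The following lemma is a Poisson version of Weingartner's functional equation for integers with dense divisors, and of its Laplace transform \cite{Weingartner}.

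\begin{lemma}\label{lem:decomposition}
For bounded measurable functions $A$ on cores and $V$ on $(0,1)$,
\begin{equation}\label{eq:decomposition}
 e^{\gE}\,\E\big(A(\kappa)V(1-|\cP|)\ind_{|\cP|<1}\big)
 =\int A(\kappa)(1-|\kappa|)\int_0^1d(x)V\big((1-|\kappa|)x\big)\,dx\,d\kappa.
\end{equation}
For every integer $j\ge1$, we have
\begin{equation}\label{eq:moments}
 n_j:=\int_0^1(1-d(x))x^{j-1}\,dx=\frac{I_j}{j(1+I_j)},\qquad
 I_j=\int_1^\infty\frac{\omega(z)\,dz}{(1+z)^{j+1}}.
\end{equation}
Moreover, $d(x)=1$ for $x>1/2$, and $1-d(x)\le1-2x$ for $1/3<x<1/2$.
\end{lemma}

\begin{proof}
The core of $\cP$ is the unique finite subset $\kappa$ that is a core and has a $(1-|\kappa|)$-dense complement. By the Mecke equation \cite[Theorem~4.4]{LP}, the left side of \eqref{eq:decomposition} equals
\[
 \int A(\kappa)\,e^{\gE}\,\E\big(\ind_{\cP\text{ is $B$-dense}}\,V(B-|\cP|)\big)\,d\kappa,\qquad B=1-|\kappa|.
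\]
The probability that $\cP$ has no point in $(B,1]$ is $B$. Conditionally on this event, $\cP/B$ has the law of $\cP$. This proves \eqref{eq:decomposition}.

Recall that $\omega(z)\,dz$ is the image of the measure $\prod_idy_i/y_i$ on non-empty sequences $y_1>\cdots>y_m>1$ under the map $z=\sum_iy_i$. So the non-empty cores with $|\kappa|\in ds$ have mass $\omega(s/(1-s))\,ds/(1-s)$. Taking $A=1$ and $V(x)=x^{j-1}$ in \eqref{eq:decomposition}, and substituting $z=s/(1-s)$, we get
\[
 \frac1j=(1+I_j)\int_0^1d(x)x^{j-1}\,dx.
\]
This is \eqref{eq:moments}.

A non-empty core has sum larger than $1/2$, and it has a single part if its sum is at most $2/3$. Hence $d(x)=1$ for $x>1/2$. For $1/3<x<1/2$, formula \eqref{eq:decomposition} and $d\le1$ give $1-d(x)\le\int_{1/2}^{1-x}ds/s\le1-2x$.
\end{proof}

We have $\omega(z)=1/z$ on $[1,2]$ and $\omega(z)=(1+\log(z-1))/z$ on $[2,3]$. For $z\ge3$ we use the standard bounds $0.56\le\omega(z)\le0.565$; see, for example, \cite{Jia}. The range $[1,3]$ contributes $0.16684$, $0.06490$ and $0.02615$ to $I_1$, $I_2$ and $I_3$, rounded to five decimals. It follows that $I_1\le0.3081$, $I_2\le0.0826$ and $I_3\ge0.02906$. By \eqref{eq:moments},
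\begin{equation}\label{eq:n}
 n_1\le0.2356,\qquad n_2\le0.03815,\qquad n_3\ge0.00941.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\lambda=0.53$. Then $W(x)=\cos\phi(x)$ with $\phi(x)=\pi(1.06x-0.09)$. By \eqref{eq:decomposition},
\begin{equation}\label{eq:J}
 \mathcal J(0.53)=\int\big(2a(\kappa)-a(\kappa)^2\big)G(|\kappa|)\,d\kappa,\qquad
 G(s)=(1-s)\int_0^1d(x)W\big((1-s)x\big)\,dx.
\end{equation}

We begin with the empty core. Put $k(x)=\cos\phi(x)-1+0.47\phi(x)^2$. We have $k(1/3)<0$, and $(1-\cos\phi)/\phi^2$ decreases on $(0,\pi)$. Hence $k\le0$ on $[0,1/3]$. On $[1/3,1/2]$ the function $k$ is convex and $k(1/2)<0.086$, so $k(x)\le0.086(6x-2)$ there. By the last part of Lemma~\ref{lem:decomposition},
\[
 \int_0^1(1-d(x))k(x)\,dx\le0.086\int_{1/3}^{1/2}(1-2x)(6x-2)\,dx<0.0008.
\]
Expanding $1-0.47\phi(x)^2$ and using \eqref{eq:n}, we obtain
\[
 \int_0^1(1-d(x))W(x)\,dx\le0.9625\,n_1+0.8851\,n_2-5.212\,n_3+0.0008<0.2123.
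\]
Since $\int_0^1W(x)\,dx=0.11203\ldots$, this gives
\begin{equation}\label{eq:empty}
 G(0)>-0.1003.
\end{equation}

For $s\ge1/2$ we have $0\le G(s)\le1-s$. From $W\le1$ and \eqref{eq:n}, we also have
\[
 G(s)\ge G_0(s):=\frac{\sin\big(\pi(0.97-1.06s)\big)+\sin(0.09\pi)}{1.06\pi}-0.2356(1-s).
\]
We now go through the non-empty cores in \eqref{eq:a}. The integrals that appear have elementary integrands, and their values can be checked with Simpson's rule.

First, the cores with one part $s\le2/3$ have $a=1$. They contribute at least
\begin{equation}\label{eq:first}
 \int_{1/2}^{2/3}G_0(s)\frac{ds}s=0.07228\ldots.
\end{equation}

Second, a core with two parts and sum $s$ splits precisely when $\max(1-s,s-1/2)<\kappa_2<1/3$. These cores contribute at least
\begin{equation}\label{eq:second}
 \begin{split}
 &\int_{2/3}^{3/4}G_0(s)\log\frac{2s-1}{(3s-1)(1-s)}\,\frac{ds}s\\
 &\qquad+\int_{3/4}^{5/6}G_0(s)\log\frac1{(3s-1)(2s-1)}\,\frac{ds}s=0.00941\ldots.
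 \end{split}
\end{equation}

Third, let $2/3<s<7/9$ and $q=11/3-4s$. The cores with one part have $a=q$ and mass $ds/s$. The cores with two parts larger than $1/3$ have $a=-q$ and mass $\log(3s-1)\,ds/s$. The expression in parentheses below is positive in this range, so together they contribute at least
\begin{equation}\label{eq:third}
 \int_{2/3}^{7/9}G_0(s)\Big(2q-q^2-(2q+q^2)\log(3s-1)\Big)\frac{ds}s=0.02035\ldots.
\end{equation}

Finally, the cores with three parts and $r\ne0$ have $3/4<s<7/9$ and $a=-2q\ge-4/3$. For given $s$, the conditions $\kappa_i<s-1/2$ define a triangle of area $(2s-3/2)^2/2$ in the $(\kappa_1,\kappa_2)$-plane. On this triangle $\kappa_1\kappa_2\kappa_3\ge(s-1/2)^2(1-s)\ge1/64$. Allowing for the six orderings, the total mass of these cores is at most
\[
 \frac{16}3\int_{3/4}^{7/9}(2s-3/2)^2\,ds=\frac1{6561}.
\]
Since $2a-a^2\ge-40/9$ and $0\le G\le1/4$ on them, they contribute at least $-0.0002$.

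Inserting this bound and \eqref{eq:empty}--\eqref{eq:third} into \eqref{eq:J}, we find
\[
 \mathcal J(0.53)>-0.1003+0.0722+0.0094+0.0203-0.0002=0.0014>0.
\]
By Proposition~\ref{prop:criterion}, we conclude that $D(0.53)>0$.
\end{proof}

\begin{remark}
If \eqref{eq:aUI} were known with $a=1$ on all cores, then $\mathcal J(\lambda)$ would be replaced by
\[
 \int_0^1W(x)\,dx=-\frac{\sin(\pi\lambda)\sin(2\pi\lambda)}{\pi\lambda}>0,
\]
and we would obtain \eqref{eq:DPC} unconditionally. The first case that we cannot handle is a core with two parts between $1/3$ and $1/2$. It asks for uniform integrability of the fourth power of a prime sum of length between $T^{1/3}$ and $T^{1/2}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABT} R.~Arratia, A.~D. Barbour and S.~Tavar\'e, \emph{Logarithmic combinatorial structures: a probabilistic approach}, European Mathematical Society, Z\"urich, 2003.

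\bibitem{BH} A.~Bondarenko and W.~Heap, \emph{Half-sized gaps between zeros of the Riemann zeta function}, arXiv:2610.26038.

\bibitem{BGMM} H.~M. Bui, D.~A. Goldston, M.~B. Milinovich and H.~L. Montgomery, \emph{Small gaps and small spacings between zeta zeros}, Acta Arith. \textbf{210} (2023), 133--153.

\bibitem{CW} R.~R. Coifman and G.~Weiss, \emph{Transference methods in analysis}, CBMS Regional Conference Series in Mathematics 31, American Mathematical Society, 1977.

\bibitem{CGGGH} J.~B. Conrey, A.~Ghosh, D.~Goldston, S.~M. Gonek and D.~R. Heath-Brown, \emph{On the distribution of gaps between zeros of the zeta-function}, Quart. J. Math. Oxford (2) \textbf{36} (1985), 43--51.

\bibitem{CGG} J.~B. Conrey, A.~Ghosh and S.~M. Gonek, \emph{A note on gaps between zeros of the zeta function}, Bull. London Math. Soc. \textbf{16} (1984), 421--424.

\bibitem{DPC} B.~Durkan and A.~Pearce-Crump, \emph{Small and large gaps between zeros of Dirichlet $L$-functions}, arXiv:2610.28527.

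\bibitem{Fujii} A.~Fujii, \emph{On the difference between $r$ consecutive ordinates of the zeros of the Riemann zeta function}, Proc. Japan Acad. \textbf{51} (1975), 741--743.

\bibitem{HRS} W.~Heap, M.~Radziwi\l\l{} and K.~Soundararajan, \emph{Sharp upper bounds for fractional moments of the Riemann zeta function}, Q. J. Math. \textbf{70} (2019), 1387--1396.

\bibitem{HY} C.~P. Hughes and M.~P. Young, \emph{The twisted fourth moment of the Riemann zeta function}, J. Reine Angew. Math. \textbf{641} (2010), 203--236.

\bibitem{Ingham} A.~E. Ingham, \emph{On the estimation of $N(\sigma,T)$}, Quart. J. Math. Oxford \textbf{11} (1940), 291--292.

\bibitem{Inoue} S.~Inoue, \emph{Small gaps between consecutive zeros of the Riemann zeta-function}, arXiv:2604.05733.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{Jia} C.~Jia, \emph{Almost all short intervals containing prime numbers}, Acta Arith. \textbf{76} (1996), 21--84.

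\bibitem{LR} J.~C. Lagarias and B.~Rodgers, \emph{Higher correlations and the alternative hypothesis}, Q. J. Math. \textbf{71} (2020), 257--280.

\bibitem{Lamzouri} Y.~Lamzouri, \emph{The distribution of small gaps between zeros of the Riemann zeta function}, arXiv:2611.14486.

\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2018.

\bibitem{Montgomery} H.~L. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. \textbf{24} (1973), 181--193.

\bibitem{MO} H.~L. Montgomery and A.~M. Odlyzko, \emph{Gaps between zeros of the zeta function}, Colloq. Math. Soc. J\'anos Bolyai \textbf{34} (1984), 1079--1106.

\bibitem{MV} H.~L. Montgomery and R.~C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) \textbf{8} (1974), 73--82.

\bibitem{Selberg} A.~Selberg, \emph{The zeta-function and the Riemann hypothesis}, C. R. Dixi\`eme Congr\`es Math. Scandinaves 1946, Copenhagen, 1947, 187--200.

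\bibitem{STTB} A.~Simoni\v c, T.~S. Trudgian and C.~L. Turnage-Butterbaugh, \emph{Some explicit and unconditional results on gaps between zeroes of the Riemann zeta-function}, Trans. Amer. Math. Soc. \textbf{375} (2022), 3239--3265.

\bibitem{Sound} K.~Soundararajan, \emph{On the distribution of gaps between zeros of the Riemann zeta-function}, Quart. J. Math. Oxford (2) \textbf{47} (1996), 383--387.

\bibitem{Titchmarsh} E.~C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, second edition, revised by D.~R. Heath-Brown, Oxford University Press, 1986.

\bibitem{Weingartner} A.~Weingartner, \emph{Integers with dense divisors 3}, J. Number Theory \textbf{142} (2014), 211--222.

\bibitem{Wu} X.~Wu, \emph{A note on the distribution of gaps between zeros of the Riemann zeta-function}, Proc. Amer. Math. Soc. \textbf{142} (2014), 851--857.

\bibitem{Zhao} T.~Zhao, \emph{Density results for $r$-gaps between zeros of the Riemann zeta-function}, arXiv:2603.17334.

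\end{thebibliography}
\end{document}
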